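\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\paragraph{\underline{Step #1}}}

\begin{document}

\begin{center}
{\Large\bf The Baxter Equation for Quantum Dimer Systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a Baxter $\Q$ operator for the quantum Goncharov--Kenyon system of an arbitrary Newton polygon. It is an explicit integral over flows on a bipartite graph, with one double sine function for each edge. We prove that these operators are compact, commute with each other and with the Hamiltonians, and are annihilated by the quantized spectral curve and by its modular dual. The same method proves the $N$-th order Baxter equation conjectured by Hikami for the $N$-reduced discrete KP equation.
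\end{abstract}

\section{Introduction}

The Baxter equation~\cite{Bax} replaces a many-body spectral problem by a difference equation, which can be viewed as a quantization of the spectral curve. For non-compact models it is derived by exhibiting a $\Q$ operator. This was done for the Toda chain in Ref.~\cite{PG}, and later for the lattice sinh-Gordon model~\cite{BT} and the $q$-Toda chain~\cite{BKP}.

Beyond $s\ell_2$, Hikami~\cite{H} showed that a product of quantum dilogarithms solves a third order Baxter equation for the discrete Boussinesq equation, and he conjectured an equation of order $N$ for $s\ell_N$. Higher order equations were subsequently obtained for $W$ algebras~\cite{BHK,Koj}, for a $q$-oscillator lattice~\cite{Ser}, and for finite-dimensional modules of quantum affine algebras~\cite{FH}. Closest to our setting is the work of Meneghelli and Teschner~\cite{MT}. They derived $\Q$ operators and Baxter equations of every order for the light-cone lattice affine Toda theory from the universal $\mathcal R$ matrix. Commuting transfer matrices made of quantum dilogarithms are also known on the cubic lattice~\cite{BKMS}.

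Goncharov and Kenyon~\cite{GK} attached a quantum integrable system to \emph{every} convex lattice polygon, by means of a dimer model on a torus. The Boussinesq chain corresponds to a triangle of height three. In general the spectral curve is the mirror curve of a toric Calabi--Yau threefold, and its quantization is expected to be the Baxter equation of the system~\cite{FHM,CGM}. To our knowledge $\Q$ operators have been available only for particular families. Recent examples are the open $q$-Toda chain~\cite{SS} and its flavored version~\cite{JKL}.

Here we establish the Baxter equation for all polygons and all minimal graphs. No $R$ matrix is used. The equation expresses that a certain Kasteleyn matrix has vanishing row sums. The entries of this matrix are differences of face variables, as in Ref.~\cite{KLRR}. Commutativity with the Hamiltonians comes from inverting these variables, a symmetry of the same kind as the M\"obius invariance of the dSKP equation, whose dimer solution is given in Ref.~\cite{ADM}.

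Section~\ref{sec:dimer} defines the $\Q$ operator and states the main result. The Baxter equation is derived in Section~\ref{sec:baxter} and its dual in Section~\ref{sec:dual}. In Section~\ref{sec:comm} the two are combined to prove that the $\Q$ operators commute. Section~\ref{sec:kp} proves the conjecture of Ref.~\cite{H}, and the last section lists what remains open.

\section{Quantum Dimer System}\label{sec:dimer}

We fix $b>0$ and set
\[
\gamma=\pi b^2,\qquad q=\e^{\ii\gamma},\qquad \kappa=b+b^{-1}.
\]
The double sine function $S(z)$ is recalled in Appendix~\ref{app:S}.

\subsection{Flows and Hamiltonians}

Let $\Gamma$ be a bipartite graph on an oriented torus, whose faces are discs and whose vertices have valence at least two. Edges point from white to black. A \emph{flow of degree $d$} is a family of numbers $s_e\in\mathbb C$ with $\sum_{e\ni v}s_e=d$ at every vertex $v$. A perfect matching is a flow of degree 1. A flow $y$ of degree 0 is a cycle, and has a class $[y]\in\mathbb C^2$ in the homology of the torus. The intersection form is $h\wedge m=h_1m_2-h_2m_1$.

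Given a matching $M_0$ and a flow $s$ of degree $d$, we write
\[
\hat s=s-d\,M_0,\qquad [s]=[\hat s].
\]
The Newton polygon $\Delta$ is the convex hull of the classes $[M]$ of all perfect matchings. We assume that its interior $\Delta^\circ$ is not empty, and that
\begin{itemize}
\item[(M)] each vertex of $\Delta$ is the class of exactly one matching, called a \emph{corner matching}, and each edge of $\Gamma$ lies in some corner matching.
\end{itemize}
Minimal (consistent) graphs satisfy (M), and every convex lattice polygon is the Newton polygon of a minimal graph~\cite{GK,Br,IU}. We take $M_0$ to be a corner matching, so that $0$ is a vertex of $\Delta$.

Number the edges at each vertex counterclockwise, starting anywhere, and put
\[
\omega_\circ(s,s')=\sum_{\text{white }w}\ \sum_{i<j}\bigl(s_{e_i}s'_{e_j}-s_{e_j}s'_{e_i}\bigr).
\]
Let $\omega_\bullet$ be the same sum over black vertices. The Goncharov--Kenyon form on cycles is $\ep=\frac12(\omega_\circ-\omega_\bullet)$.

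For a simple oriented cycle $C$, let $s_L(C)$ and $s_R(C)$ be the sums of $s_e$ over the half-edges attached to $C$ on its left and on its right. For a cycle $y$, a white vertex of $C$ contributes ``right minus left'' to $\omega_\circ(y,C)$, and a black vertex contributes ``left minus right'' to $\omega_\bullet(y,C)$. So $\frac12(\omega_\circ+\omega_\bullet)(y,C)$ is the flux of $y$ across $C$, and on cycles we have
\begin{equation}\label{forms}
2\,\ep(y,C)=y_R(C)-y_L(C),\qquad
\omega_\circ(y,y')=\ep(y,y')+[y]\wedge[y'] .
\end{equation}
For a flow $\rho$ of degree 1, summation over the vertices of $C$ gives
\begin{equation}\label{sides}
\sum_{e\in C}(1-2\rho_e)=\rho_L(C)+\rho_R(C).
\end{equation}
We shall also use that every real cycle decomposes into simple cycles without cancellation,
\begin{equation}\label{decomp}
x=\sum_j c_jC_j,\qquad c_j>0,\qquad |x_e|=\sum_jc_j\,|(C_j)_e| .
\end{equation}
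We write $|x|=\sum_e|x_e|$.

The quantum system is generated by operators $\xi(y)$, linear in the cycle $y$ and self-adjoint for real $y$, with
\begin{equation}\label{weyl}
W(y)=\e^{2\pi\xi(y)},\qquad W(y)\,W(y')=\e^{\pi\ii\,\ep(y,y')}\,W(y+y').
\end{equation}
We work in an irreducible Schr\"odinger representation. There $\xi$ takes arbitrary real values, the Casimirs, on the real kernel of $\ep$. The Hamiltonians are
\begin{equation}
H_m=\sum_{[M]=m}W(b\hat M),\qquad m\in\Delta\cap\mathbb Z^2 .
\end{equation}
Unbounded operators are understood as forms on the dense space $\mathcal G$ spanned by the coherent states. This space is invariant under all $W(y)$. For $\varphi,\psi\in\mathcal G$ the function $\langle\varphi,W(y)\psi\rangle$ is entire, and it is bounded when $\re y$ is bounded.

\subsection{The $\Q$ Operator}

A purely algebraic argument, given in Step 1 of the next section, shows that
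\begin{equation}\label{central}
\hat M\in\ker\ep\qquad\text{for every corner matching $M$.}
\end{equation}
By a \emph{charge} we mean a convex combination $\rho$ of all corner matchings with strictly positive coefficients. Then $\rho_e>0$ for all $e$, and $\xi(\hat\rho)$ is a scalar. Every point of $\Delta^\circ$ is the class of a charge. Charges play the role that angle structures play in Ref.~\cite{AK}.

For $h\in\mathbb C^2$ with $\re h\in\kappa\Delta^\circ$, choose a charge with $\kappa[\rho]=\re h$ and define
\begin{equation}\label{Q}
\Q(h)=\int_{[x]=\im h}K(s)\,W(-\hat s)\,\dd x,\qquad
K(s)=\prod_{e}S(s_e),\qquad s=\kappa\rho+\ii x .
\end{equation}
Here $x$ runs over real cycles, and $\dd x$ is the translate of a fixed Lebesgue measure on the null-homologous ones. Put $\sigma_m=(-1)^{m_1m_2+m_1+m_2}$.

\medskip\noindent\textbf{Theorem.} {\it For every graph satisfying {\rm(M)}, every $b>0$ and all Casimirs, the following hold.
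\begin{itemize}
\item[\rm(Q1)] $\Q(h)$ is compact, independent of $\rho$ and holomorphic in $h$, and $\Q(h)^*=\Q(\bar h)$. Its norm decays exponentially in $\im h$, locally uniformly in $\re h$.
\item[\rm(Q2)] For $\re h\in b^{-1}\Delta^\circ$, the forms $H_m\Q(h+bm)$ and $\Q(h+bm)H_m$ are equal and bounded, and for both signs
\begin{equation}\label{baxter}
\sum_{m\in\Delta\cap\mathbb Z^2}\sigma_m\,\e^{\pm\pi\ii b\,h\wedge m}\,H_m\,\Q(h+bm)=0 .
\end{equation}
\item[\rm(Q3)] The same $\Q$ satisfies {\rm(Q2)} with $b$ replaced by $b^{-1}$, including in $H_m$.
\item[\rm(Q4)] $[\Q(h),\Q(h')]=0$ for all $h,h'$.
\end{itemize}
For each $h$, the operator $\Q(h)$ is non-zero for all Casimirs outside a proper analytic subset.}
\medskip

To interpret eq.~\eqref{baxter}, set $D^\pm_mf(h)=\e^{\pm\pi\ii b\,h\wedge m}f(h+bm)$. Then
\[
D^\pm_mD^\pm_{m'}=q^{\pm m\wedge m'}D^\pm_{m+m'},\qquad [D^+_m,D^-_{m'}]=0 .
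\]
These operators are the left and right multiplications by the Weyl ordered monomial $z^m$ of a quantum torus, written on Weyl symbols. So eq.~\eqref{baxter} says that the quantization of the spectral curve $\sum_m\sigma_mH_mz^m=0$ annihilates $\Q$ from both sides.

We prove (Q1) now. Let $\rho$ be any flow of degree 1 with all $\rho_e>0$. Eqs.~\eqref{Sbound}, \eqref{sides} and \eqref{decomp} give, locally uniformly in $\rho$,
\begin{equation}\label{Kbound}
|K(\kappa\rho+\ii x)|\le \text{const}\cdot\exp\Bigl(-\frac{\pi\kappa}{2}\sum_e(1-2\rho_e)|x_e|\Bigr)\le\text{const}\cdot \e^{-c|x|},\qquad c>0 .
\end{equation}
For a charge, $W(-\hat s)$ is a fixed scalar times the unitary $W(-\ii x)$. This gives convergence and decay. The integrand is holomorphic along differences of corner matchings, which are central and whose classes span $\mathbb C^2$. Hence $\Q$ is independent of $\rho$, by Cauchy's theorem, and holomorphic in $h$. For the same reason the null-homologous cycles map onto the quotient of all cycles by $\ker\ep$. Thus $\Q(h)$ is the Weyl transform of an integrable function on a symplectic space, and so it is compact. The formula for the adjoint follows from $\overline{S(z)}=S(\bar z)$.

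All Casimirs are reached by replacing $\xi$ with $\xi+l$, where $l$ is a real linear form. This inserts $\e^{-2\pi\ii\, l(x)}$ in eq.~\eqref{Q}, up to a scalar factor. The result is real analytic in $l$, and is not identically zero by uniqueness of Fourier transforms. This proves the last sentence of the Theorem.

\section{Baxter Equation}\label{sec:baxter}

In this section $s$ is a flow of degree $b^{-1}$ and $h=[s]$. We introduce
\begin{equation}\label{Z}
Z^\pm_m(s)=\sum_{[M]=m}\e^{\pm\pi\ii b\,\ep(\hat s,\hat M)}\prod_{e\in M}2\sin(\pi b s_e).
\end{equation}

\step{0}
We first express these sums by determinants. Lift $\Gamma$ to the plane, and assign numbers $u_f\ne0$ to the faces by the rule
\[
u_{\mathrm{left}(e)}=\e^{2\pi\ii b s_e}\,u_{\mathrm{right}(e)} .
\]
This is consistent because $s$ has degree $b^{-1}$. Translation by $m\in\mathbb Z^2$ multiplies $u$ by $\mu^m=\e^{2\pi\ii b\,h\wedge m}$. Let $f(w)$ be the face preceding the first edge at a white vertex $w$. For an edge $e$ at $w$ put
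\begin{equation}\label{A}
A^\pm_e=\frac{u^{\pm1}_{\mathrm{left}(e)}-u^{\pm1}_{\mathrm{right}(e)}}{u_{f(w)}^{\pm1}}
=\mp2\ii\,\sin(\pi bs_e)\,\e^{\pm\pi\ii b\,\omega_\circ(s,e)} .
\end{equation}
For $\chi\in(\mathbb C^*)^2$, let $A^\pm(\chi)$ be the map $F\mapsto\bigl(\sum_{e=wv}A_e^\pm F(v)\bigr)_w$ on functions of the black vertices with $F(v+m)=\chi^mF(v)$.

We expand its determinant over matchings. By eq.~\eqref{forms},
\[
b\,\omega_\circ(s,M)=\omega_\circ(M_0,M)+b\,\omega_\circ(\hat s,M_0)+b\,\ep(\hat s,\hat M)+b\,h\wedge[M].
\]
The cycle $\hat M$ is a union of disjoint loops. A loop with $k$ white vertices contributes $(-1)^{k-1}$ to $\sgn M/\sgn M_0$, and $(-1)^k$ to $(-1)^{\omega_\circ(M_0,M)}$. So each loop carries the sign $-1$.

Each loop is itself $\hat M'$ for a matching $M'\neq M_0$, so by (M) its class lies in $\Delta\setminus\{0\}$. Disjoint non-contractible loops have the same primitive class up to sign, and the signs agree because $0$ is a vertex of $\Delta$. If $[M]=m$, the number of loops is therefore $\gcd(m_1,m_2)$, and the total sign is $\sigma_m$. Writing $\doteq$ for equality up to a non-zero constant times a monomial in $\chi$, we find
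\begin{equation}\label{det}
\det A^\pm(\chi)\doteq\sum_m\sigma_m\,\e^{\pm\pi\ii b\,h\wedge m}\,Z^\pm_m(s)\,\chi^m .
\end{equation}
The sum of $A^\pm_e$ around a white vertex telescopes to zero. Hence $A^\pm(1)$ annihilates the constants, and
\begin{equation}\label{zero}
\sum_m\sigma_m\,\e^{\pm\pi\ii b\,h\wedge m}\,Z^\pm_m(s)=0 .
\end{equation}

\step{1}
We next show that
\begin{equation}\label{inv}
Z^+_m(s)=Z^-_m(s).
\end{equation}
For every corner $c$ at a white vertex, join the two adjacent black vertices by an arc inside the face $f(c)$ of that corner. This gives a cell decomposition of the torus. Its 0-cells are the black vertices, its 1-cells are the arcs, and its 2-cells are the white vertices and the faces of $\Gamma$. Each arc is oriented counterclockwise around its white vertex. Let $C^i_\chi$ be the $i$-cochains on the plane with multiplier $\chi$. For $\chi\ne1$ the complex $0\to C^0_\chi\to C^1_\chi\to C^2_\chi\to0$ is exact.

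Consider the square matrix
\[
N^\pm(\chi):\quad C^1_\chi\ni\theta\ \longmapsto\ \Bigl(\dd\theta,\ \Bigl(u_{f(w)}^{\mp1}\sum_{c\text{ at }w}u_{f(c)}^{\pm1}\,\theta_c\Bigr)_w\Bigr).
\]
It sends $\dd F$ to $(0,-A^\pm(\chi)F)$. So $\det N^\pm=\tau\det A^\pm$, where $\tau(\chi)$ is the torsion of the complex. The rational function $\tau$ has no zero or pole on $(\mathbb C^*)^2$ outside one point. Therefore $\tau\doteq1$.

Now put $\theta'_c=u_{f(c)}\theta_c$, which has multiplier $\chi\mu$. On a face $f$ we have $\dd\theta'=u_f\,\dd\theta$. At a white vertex the pair $(\sum\theta'_c,\sum u_{f(c)}^{-1}\theta'_c)$ equals $(\sum u_{f(c)}\theta_c,\sum\theta_c)$. Thus $N^-(\chi\mu)$ and $N^+(\chi)$ differ by a permutation of rows and by rescalings of rows and columns that do not depend on $\chi$. By eq.~\eqref{det},
\[
\sum_m\sigma_m\,\e^{\pi\ii b\,h\wedge m}Z_m^+\chi^m\doteq\sum_m\sigma_m\,\e^{\pi\ii b\,h\wedge m}Z_m^-\chi^m .
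\]
For generic $s$ both sides have Newton polygon $\Delta$, and $Z_0^+=Z_0^-\neq0$. So the two sides are equal, which proves eq.~\eqref{inv}. We write $Z_m$ for the common value.

At a vertex of $\Delta$ the sum \eqref{Z} has one term. Then eq.~\eqref{inv} reads $\e^{2\pi\ii b\,\ep(y,\hat M)}=1$ for all cycles $y$, and this is eq.~\eqref{central}.

\step{2}
Let $\re h=b^{-1}[\rho]$ for a charge $\rho$, and let $[M]=m$. By eq.~\eqref{Kbound}, a matrix element of $\Q(h+bm)$ on $\mathcal G$ may be computed on any contour of the same class on which all real parts are positive. We use the contour $s+bM$ with $s=b^{-1}\rho+\ii x$. Eqs.~\eqref{Sprop} and \eqref{weyl} give
\[
K(s+bM)=K(s)\prod_{e\in M}2\sin(\pi bs_e),\qquad
W(b\hat M)\,W(-\hat s-b\hat M)=\e^{\pi\ii b\,\ep(\hat s,\hat M)}\,W(-\hat s).
\]
Multiplication in the opposite order inverts the exponential factor. Summing over $M$ and using eq.~\eqref{inv}, we obtain
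\begin{equation}\label{T}
H_m\Q(h+bm)=\Q(h+bm)H_m=T_m(h),\qquad
T_m(h)=\int_{[x]=\im h}K(s)\,Z_m(s)\,W(-\hat s)\,\dd x .
\end{equation}
Now eq.~\eqref{zero} gives the Baxter equation \eqref{baxter}.

\step{3}
It remains to show that $T_m(h)$ is bounded. For large $b$ this uses cancellations in the sum \eqref{Z}. After like terms are collected, $Z_m$ is a combination of exponentials $\e^{-\pi\ii b\,l(\hat s)}$, where the real linear forms $l$ and the coefficients do not depend on $b$. Let $D(x)$ be the maximum of $l(x)$ over the forms that occur. This function is subadditive and positively homogeneous.

Let $C$ be a simple cycle, and put $a=\frac12\bigl((M_0)_L(C)-(M_0)_R(C)\bigr)$. By eqs.~\eqref{forms} and \eqref{sides},
\begin{align*}
\sum_{e\in M}|C_e|+\ep(\hat M,C)&=\tfrac12|C|-M_L(C)+a,\\
\sum_{e\in M}|C_e|-\ep(\hat M,C)&=\tfrac12|C|-M_R(C)-a .
\end{align*}
The two expressions $Z_m^\pm$ thus give $D(C)\le\frac12|C|\pm a$. Both bounds hold, so $D(C)\le\frac12|C|$. By eq.~\eqref{decomp} we get $D(x)\le\frac12|x|$ for all real cycles. Together with eq.~\eqref{Sbound} this yields
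\begin{equation}\label{Tbound}
|K(s)Z_m(s)|\le\text{const}\cdot\exp\Bigl(-\frac{\pi}{2b}\sum_e(1-2\rho_e)|x_e|\Bigr).
\end{equation}
So the integral \eqref{T} converges absolutely, and (Q2) is proved. Since $\overline{Z_m^+(s)}=Z^-_m(\bar s)$, we also have $T_m(h)^*=T_m(\bar h)$.

\section{Duality}\label{sec:dual}

None of $S$, $\kappa$ and $W$ changes under $b\to b^{-1}$, that is, under $\gamma\to\pi^2/\gamma$. Hence $\Q(h)$ does not change. With $\tilde H_m=\sum_{[M]=m}W(b^{-1}\hat M)$ we get
\begin{equation}\label{dual}
\sum_m\sigma_m\,\e^{\pm\pi\ii b^{-1}h\wedge m}\,\tilde H_m\,\Q(h+b^{-1}m)=0,\qquad \re h\in b\Delta^\circ ,
\end{equation}
and the rest of (Q3).

For suitable polygons the two Baxter equations together determine their solution. The following statement is proved in Appendix~\ref{app:unique}.

\medskip\noindent\textbf{Lemma.} {\it Let $b<1$ with $b^2$ irrational, and let $\Delta$ be a lattice triangle with vertices $(0,0)$, $(0,1)$, $(A,B)$, where $A\ge1$. In eqs.~\eqref{baxter} and \eqref{dual}, replace $H_m$ and $\tilde H_m$ by numbers $E_m$ and $\tilde E_m$ which are non-zero at the vertices. Consider the scalar solutions $f(h)$ that are holomorphic for $\re h\in\kappa\Delta^\circ$ and decay as in {\rm(Q1)}. They form a space of dimension at most one.}

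\section{Commutativity}\label{sec:comm}

We now prove (Q4). By duality and by continuity in $b$, it is enough to treat $b<1$ with $b^2$ irrational.

\step{0}
Fix $m$, and write $R(h)=\Q(h+bm)$ and $T=T_m$. We need the relation
\begin{equation}\label{TR}
T(h)\,R(h')=R(h)\,T(h')\qquad\text{for all }b>0 .
\end{equation}
Fix the imaginary parts of $h,h'$, and charges with $\re h=b^{-1}[\rho]$ and $\re h'=b^{-1}[\rho']$.

For small $b$, the term of each single matching $M$ in eq.~\eqref{T} converges absolutely, because $K$ decays at a rate of order $b^{-1}$ while the other factors grow at a rate of order $b$. As $\mathcal G$ is a core for the self-adjoint operator $W(b\hat M)$, the ranges of $R(\bar h)$ and $R(h')$ lie in its domain. The operator $H_m$ is symmetric on the intersection of these domains. Therefore
\[
\langle T(\bar h)\varphi,R(h')\psi\rangle=\langle R(\bar h)\varphi,T(h')\psi\rangle ,
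\]
which is eq.~\eqref{TR} for small $b$.

The representation \eqref{weyl} does not involve $b$. We may integrate $R(h)$ over $b^{-1}\rho+b\nu+\ii x$, where $\nu$ is a fixed convex combination of corner matchings with $[\nu]=m$. The exponential decay in eqs.~\eqref{Kbound} and \eqref{Tbound} persists for complex $b$ near the positive axis. So both sides of eq.~\eqref{TR} are analytic in $b$, and the relation holds for all $b>0$. In particular it holds for the dual Hamiltonians too.

\step{1}
We reduce the Baxter equations to scalar ones. The $\Q(h)$ form a self-adjoint family of compact operators. The Hilbert space is therefore the orthogonal sum of their common kernel and of irreducible invariant subspaces~\cite[\S1.4]{Arv}. Let $\mathcal K$ be one of these subspaces, and $P$ its projection.

By analyticity there is a real $h_0$ with $R(h_0)\neq0$ on $\mathcal K$. By eq.~\eqref{TR}, the self-adjoint operators $R(h_0)$ and $PT(h_0)$ on $\mathcal K$ commute, and the first is compact. So there are $v\neq0$ in $\mathcal K$ and real numbers $r\ne0$ and $E_m$ with $R(h_0)v=rv$ and $PT(h_0)v=E_mrv$. For every $h$,
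\[
PT(h)\,v=r^{-1}PT(h)R(h_0)\,v=r^{-1}R(h)PT(h_0)\,v=E_mR(h)\,v .
\]
The vectors of $\mathcal K$ satisfying $PT(h)v=E_mR(h)v$ for all $h$ form a closed subspace. By eq.~\eqref{TR} it is invariant under all $R(h')$, and by analyticity under all $\Q(h')$. Hence it is all of $\mathcal K$.

The same argument applies to $\tilde H_m$. Consequently all matrix elements of $\Q(h)$ on $\mathcal K$ solve the same scalar Baxter equations, with real coefficients $E_m$, $\tilde E_m$. At the vertices of $\Delta$ these are the positive scalars $H_m$, $\tilde H_m$.

\step{2}
Let $\Gamma_{N,L}$ be the honeycomb graph with black vertices $v_{n,a}$ and white vertices $w_{n,a}$, where $n\in\mathbb Z/L$ and $a\in\mathbb Z/N$. The vertex $w_{n,a}$ is joined to $v_{n,a}$, $v_{n+1,a}$ and $v_{n+1,a-1}$, and the edges $w_{n,a}v_{n,a}$ form $M_0$.

A matching amounts to $j\le N$ non-intersecting strands, each of which stays or moves by one unit at every step $n\to n+1$. So $\Delta$ is the triangle with vertices $(0,0)$, $(N,0)$, $(N,-L)$. The three families of edges are the corner matchings, and (M) holds.

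If $\gcd(N,L)=1$, a change of basis of $\mathbb Z^2$ brings $\Delta$ to the form in the Lemma. By Step 1, on each $\mathcal K$ the operator $\Q(h)$ is then a scalar function times a fixed operator. This proves (Q4) for $\Gamma_{N,L}$ with $N$ and $L$ coprime.

\step{3}
We pass to a general graph by deleting edges, as is done in Ref.~\cite{IU} for classical dimer models. Let $G$ be a bipartite graph on the torus with disc faces, and $M_0$ a perfect matching. From now on \emph{directed} refers to the orientation in which the edges of $M_0$ are reversed. We call $(G,M_0)$ \emph{admissible} if $G$ is strongly connected and no directed cycle is contractible.

For a flow $t$ of degree $2\kappa$ and $\delta\in\mathbb R^2$ put
\begin{equation}\label{I}
I_G(t,\delta)=\int_{[x]=\delta}\e^{-\pi\ep(x,\hat t)}\prod_eS\bigl(\tfrac12t_e+\ii x_e\bigr)\,S\bigl(\tfrac12t_e-\ii x_e\bigr)\,\dd x .
\end{equation}
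Let $\re t=2\kappa\rho$ with all $\rho_e>0$. The integrand is $O(\e^{-\pi\kappa\, n_\rho(x)})$, where
\[
n_\rho(x)=\sum_e(1-2\rho_e)|x_e|+2\ep(x,\hat\rho).
\]
This function is additive in the decomposition \eqref{decomp}, and on simple cycles
\begin{equation}\label{n}
n_\rho(C)=2\rho_L(C)+(M_0)_R(C)-(M_0)_L(C).
\end{equation}
If neither $C$ nor $-C$ is directed, some edge of $M_0$ leaves $C$, so $n_\rho(C)>0$ for $\rho$ near $M_0$. Otherwise $n_\rho(C)=2\rho_L(C)$. This is positive, since $C$ is non-contractible and so cannot bound a face. Hence $I_G$ is holomorphic in $t$ when $\rho$ is positive and near $M_0$. We consider the property
\begin{itemize}
\item[(P)] $I_G(t,\delta)=I_G(t,-\delta)$ for all $\delta$, whenever $\rho$ is positive and near enough to $M_0$.
\end{itemize}

For a graph satisfying (M), this is equivalent to (Q4). Indeed, take a charge $\rho$ near $M_0$ and $\re h=\re h'=\kappa[\rho]$. Eq.~\eqref{weyl} gives
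\[
\Q(h)\,\Q(h')=\int_{[y]=\im(h+h')}I_\Gamma\bigl(t,\tfrac12\im(h-h')\bigr)\,W(-\hat t)\,\dd y,\qquad t=2\kappa\rho+\ii y .
\]
So (P) implies commutativity for these $h,h'$, and then for all $h,h'$ by analyticity. Conversely, (Q4) for all Casimirs gives the identity in (P) for $\re t=2\kappa\rho$, by uniqueness of Fourier transforms. It extends to the other $t$ by analyticity.

Property (P) is preserved by the following two moves between admissible pairs.

(a) \emph{Contraction of a two-valent vertex, which merges its two neighbors, or the inverse move.} Flows on the two graphs correspond bijectively, and $\ep$ is unchanged by eq.~\eqref{forms}. The factors of the two contracted edges cancel because $S(z)S(\kappa-z)=1$. So $I_G$ is unchanged, up to the normalization of the measure.

(b) \emph{Deletion of an edge $e\notin M_0$.} Let $G'=G\setminus e$, and let $t'$ be a flow on $G'$ as in (P). Take a directed cycle $C_0$ through $e$, and put $t=t'+\alpha C_0$, so that $t_e=\alpha$. As $\alpha\downarrow0$,
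\[
2\pi\alpha\,S(\tfrac\alpha2+\ii x_e)\,S(\tfrac\alpha2-\ii x_e)
\]
tends to the delta function of $x_e$. It is bounded by a constant times $\bigl(\alpha+\frac{\alpha}{\alpha^2+x_e^2}\bigr)\e^{-\pi(\kappa-\alpha)|x_e|}$.

The numbers \eqref{n} stay positive at $\alpha=0$. Indeed a directed cycle has an edge of $G'$ on each side: if it avoids $e$ this follows from admissibility of $G'$, and if it contains $e$ it follows from admissibility of $G$. So the exponential decay is uniform in $\alpha$. Moreover $e$ separates two distinct faces, so $x_e$ can be taken as one of the integration variables. Hence $\alpha I_G(t,\delta)\to c\,I_{G'}(t',\delta)$ with $c>0$ independent of $\delta$, and (P) passes from $G$ to $G'$.

In Appendix~\ref{app:honey} we show that every graph satisfying (M) is admissible, and is obtained by these moves from some $\Gamma_{N,L}$ with $N,L$ coprime. With Step 2 this proves (Q4), and completes the proof of the Theorem.

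\section{$N$-reduced Discrete KP Equation}\label{sec:kp}

The operator of Ref.~\cite{H} has a single spectral parameter, and is not a value of eq.~\eqref{Q}. The row sum argument of Section~\ref{sec:baxter} nevertheless applies to it.

Let $\chi^{(a)}_n=\sum_{c\le a}\Delta\phi_n^{(c)}$ be the lattice fields of Ref.~\cite{H}, with $n\in\mathbb Z/L$, $L\ge3$, and $\chi_n^{(N)}=0$. For $s\in\mathbb C^N$, with indices taken modulo $N$, we set
\[
2\pi b\,\eta_{n,a}=\chi_n^{(a)}-\frac1N\sum_c\chi^{(c)}_n,\qquad \eta_n(s)=\sum_as_a\eta_{n,a}.
\]
The non-zero commutators of that paper then read
\begin{equation}
[\eta_{n+1}(s),\eta_n(s')]=\frac{\ii}{2\pi}B(s,s'),\qquad
[\eta_n(s),\eta_n(s')]=\frac{\ii}{2\pi}\bigl(B(s',s)-B(s,s')\bigr).
\end{equation}
Here $B(s,s')=\sum B_{a-c}\,s_as'_c$, and $B_k=\frac{N-1-2k}{2N}$ for $0\le k<N$. Both $\eta_n$ and $B$ vanish on constant vectors.

The product of the exponentials $\e^{-2\pi\eta_n(s_n)}$ around the periodic chain is understood as
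\begin{equation}\label{V}
V(s)=\exp\Bigl(\pi\ii\sum_{n\in\mathbb Z/L}B(s_{n+1},s_n)\Bigr)\exp\Bigl(-2\pi\sum_n\eta_n(s_n)\Bigr).
\end{equation}
That is, site $n+1$ stands to the left of site $n$ for every $n$ modulo $L$. We extend this rule multilinearly and denote it by $\prod^\curvearrowleft$. In this section the central elements act as additional coordinates. Matrix elements of $V(s)$ on $\mathcal G$ then have Gaussian decay in $\im s$ modulo constants, which justifies the contour shifts below.

With $\Theta_\gamma(z)=\Phi_\gamma(z)\Phi_\gamma(-z)$, Hikami's operator is $\Q_N(\lambda)=\prod^\curvearrowleft_n\mathcal L_n(\lambda)$, where
\begin{equation}\label{L}
\mathcal L_n(\lambda)=\frac1{\Phi_\gamma(\lambda+\chi_n^{(N-1)})}\cdots\frac1{\Phi_\gamma((N-1)\lambda+\chi_n^{(1)})}\cdot
\frac{\Theta_\gamma(\chi_n^{(1)})}{\Phi_\gamma(\lambda-\chi_n^{(1)})}\cdots\frac{\Theta_\gamma(\chi_n^{(N-1)})}{\Phi_\gamma(\lambda-\chi_n^{(N-1)})}.
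\end{equation}
His Lax matrix is $\diag(\e^{2\pi b\eta_{n,a}})\,\mathbf X(\lambda)$, with $\mathbf X=\sum_{k=0}^{N-1}\e^{-k\lambda}\mathbf C^k$ and $\mathbf C=\sum_a\mathbf E_{a+1,a}$. We take the transfer matrix for the representation $[1^k]$ to be the one built from its $k$-th exterior power,
\begin{align}
t_k(\lambda)&=\Tr\prod_n^\curvearrowleft g_k(\lambda)\,\diag\bigl(\e^{2\pi b\,\eta_n(1_J)}\bigr)_{|J|=k}\ \Lambda^k\mathbf X(\lambda),\\
g_k(\lambda)&=q^{\frac{k(N-k)}{2N}}\,\e^{(N-k)\lambda}\prod_{r=1}^{k-1}\frac{q^{2r}\e^{N\lambda}-1}{1-\e^{-N\lambda}} ,\nonumber
\end{align}
where $1_J$ is the indicator vector of $J\subset\mathbb Z/N$. Note that $t_N(\lambda)=\prod_{r=1}^{N-1}(q^{2r}\e^{N\lambda}-1)^L$ is a scalar. We shall prove that for every $N\geq2$
\begin{equation}\label{KP}
\Q_N(\lambda)+\sum_{k=1}^N(-1)^k\,t_k(\lambda_k)\,\Q_N(\lambda_k)=0,\qquad\lambda_k=\lambda-\frac{2k}N\,\ii\gamma ,
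\end{equation}
as an identity of forms on $\mathcal G$, meromorphic in $\im\lambda<0$. This is the equation conjectured in Ref.~\cite{H}, with all normalizations determined. For $N=3$ it is the main result of that paper.

Put $u=\ii\lambda/(2\pi b)$. In Appendix~\ref{app:L} we show that
\begin{equation}\label{LF}
\mathcal L_n(\lambda)=\frac1{c(u)}\int_{\sum s_a=Nu}\ \prod_{a=1}^NS(s_a)\ \e^{-2\pi\eta_n(s)}\,\dd s,\qquad c(u)=\e^{-\pi\ii N(N-1)u^2/2}\,S(Nu),
\end{equation}
where $s_a\in u+\ii\mathbb R$. Kernels of this type also appear in Ref.~\cite{MT}. Thus $\Q^0(u)=c(u)^L\Q_N(\lambda)$ is the integral of $V(s)$ against $\prod_{n,a}S(s_{n,a})$.

Let $\overline{\mathbf X}(\lambda)=1-\e^{-\lambda}\mathbf C^{-1}$. By Jacobi's identity for complementary minors,
\[
t_k=\bigl(g_k\,(1-\e^{-N\lambda})^{k-1}\bigr)^L\,\bar t_{N-k},\qquad
\bar t_j=\sum_{|I_n|=j}\ \prod_n\overline{\mathbf X}_{I_{n+1},I_n}\ V(-b1_J).
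\]
Here $J_n$ is the complement of $I_n$, and $\overline{\mathbf X}_{I,I'}$ denotes a minor. The terms of $\bar t_j$ correspond to the $j$-strand matchings of $\Gamma_{N,L}$.

We compute $\bar t_{N-k}(\lambda_k)\,\Q^0(u+kb/N)$ on the contour $s+b1_J$, where $\sum_as_{n,a}=Nu$. Put $\beta_{n,a}=B(s_n,e_a)$, with $e_a$ the unit vectors. Then $\beta_{n,a+1}-\beta_{n,a}=u-s_{n,a}$ and $B(e_a,s_n)=-\beta_{n,a+1}$. From eq.~\eqref{V} we get
\[
V(-b1_J)\,V(s+b1_J)=V(s)\prod_nq^{2B(1_{I_{n+1}},1_{I_n})}\prod_{a\in I_n}\e^{\pi\ii b(\beta_{n,a+1}+\beta_{n,a}-2\beta_{n+1,a})}.
\]
For $0<k<N$, a non-zero minor $\overline{\mathbf X}_{I,I'}$ equals $\pm\e^{-r\lambda}$, where $I'$ arises from $I$ by raising $r$ elements by one. In that case $2B(1_I,1_{I'})=k(N-k-2r)/N$. Hence
\[
q^{2B(1_I,1_{I'})}\,\overline{\mathbf X}_{I,I'}(\lambda_k)=q^{k(N-k)/N}\,\overline{\mathbf X}_{I,I'}(\lambda),
\]
and this is trivially true for $k=0$ and $k=N$. The coefficient of $V(s)$ in $\bar t_{N-k}(\lambda_k)\Q^0(u+kb/N)$ is therefore
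\[
q^{Lk(N-k)/N}\prod_{n,a}S(s_{n,a}+b)\cdot\Tr\Lambda^{N-k}\bigl(\mathbf D_L\overline{\mathbf X}(\lambda)\cdots\mathbf D_1\overline{\mathbf X}(\lambda)\bigr),
\]
with the numerical matrices
\[
\mathbf D_n=\diag\Bigl(\frac{\e^{\pi\ii b(\beta_{n,a+1}+\beta_{n,a}-2\beta_{n+1,a})}}{2\sin(\pi bs_{n,a})}\Bigr).
\]

Let $z_n$ be the vector with entries $\e^{-2\pi\ii b\beta_{n,a}}$. Then $(\overline{\mathbf X}z_n)_a=(1-\e^{2\pi\ii bs_{n,a}})\,z_{n,a}$, so that
\[
\mathbf D_n\overline{\mathbf X}(\lambda)\,z_n=-\ii\,\e^{-\lambda/2}\,z_{n+1}.
\]
The matrix under the trace thus has the eigenvalue $(-\ii\e^{-\lambda/2})^L$. Its characteristic equation gives
\begin{equation}\label{KP0}
\sum_{k=0}^N(-1)^k\bigl((-\ii)^k\e^{-k\lambda/2}q^{-k(N-k)/N}\bigr)^L\ \bar t_{N-k}(\lambda_k)\,\Q^0(u+kb/N)=0 .
\end{equation}
Finally $\bar t_N=(1-\e^{-N\lambda})^L$, and by eq.~\eqref{Sprop}
\[
\frac{c(u+kb/N)}{c(u)}=\ii^k\,\e^{-k\lambda/2}\,q^{-\frac{k(N-k)}{2N}}\prod_{r=0}^{k-1}(q^{-2r}\e^{N\lambda}-1).
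\]
Dividing eq.~\eqref{KP0} by $c(u)^L(1-\e^{-N\lambda})^L$, we arrive at eq.~\eqref{KP}.

The right hand side of eq.~\eqref{LF} is invariant under $b\to b^{-1}$ at fixed $u$ and $\eta$. So the dual equation conjectured in Ref.~\cite{H}, with shifts $2\pi\ii k/N$, holds as well.

\section{Concluding Remarks}

The single formula \eqref{Q} gives commuting Baxter operators for all Newton polygons, and their Baxter equation is the quantized spectral curve. By Step 1 of Section~\ref{sec:comm}, every non-zero joint eigenvalue of the $\Q(h)$ is a holomorphic and exponentially decaying solution of the scalar quantum curve and of its dual, with real coefficients.

We have not proved the converse, that every such solution is an eigenvalue. Nor have we examined the common kernel of the $\Q(h)$. Both points would enter a derivation of the quantization conditions of Ref.~\cite{FHM} from eq.~\eqref{baxter}.

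\appendix
\section{Double Sine Function}\label{app:S}

Faddeev's function and the double sine function are defined by
\begin{gather*}
\Phi_\gamma(\varphi)=\exp\int_{\mathbb R+\ii0}\frac{\e^{-\ii\varphi x}}{4\sinh(\gamma x)\sinh(\pi x)}\frac{\dd x}x,\\
\Phi(z):=\Phi_\gamma(2\pi bz)=\e^{\pi\ii(b^2+b^{-2})/24}\,\e^{\pi\ii z^2/2}\,S(\tfrac\kappa2+\ii z).
\end{gather*}
We use the following known facts~\cite{FKV,BT,Rains}.
\begin{itemize}
\item $S$ is meromorphic, invariant under $b\to b^{-1}$, and real on the real axis. Its poles are at $-jb-kb^{-1}$ with $j,k\in\mathbb Z_{\ge0}$, and
\begin{equation}\label{Sprop}
S(z+b)=2\sin(\pi bz)\,S(z),\qquad S(z)\,S(\kappa-z)=1,\qquad\lim_{z\to0}2\pi z\,S(z)=1 .
\end{equation}
\item Away from the poles, and uniformly for bounded real $a$,
\begin{equation}\label{Sbound}
|S(a+\ii x)|\le\text{const}\cdot\e^{-\pi(\kappa/2-a)|x|}.
\end{equation}
The function is analytic in $b$ near the positive axis. There the bound holds locally uniformly in $b$, with $\re\kappa$ in place of $\kappa$.
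\item If $\re(-\ii w)>0$, $\re(\ii v+\ii w)>0$ and $\re(\ii v)<\kappa$, then
\begin{equation}\label{beta}
\int_{\mathbb R}\frac{\Phi(p-v/2)}{\Phi(p+v/2)}\,\e^{-2\pi\ii wp}\,\dd p=\frac{S(-\ii w)\,S(\ii v+\ii w)}{S(\ii v)} .
\end{equation}
\end{itemize}

\section{Proof of the Lemma}\label{app:unique}

We use the coordinates $p=h_1$ and $r=h_2-Bh_1/A$. A lattice point of $\Delta$ has $0\le r_m\le1$, and $h\wedge m=p\,r_m-r\,p_m$. Put $c_m=\sigma_mE_m$. The two equations \eqref{baxter} are equivalent to
\begin{equation}\label{rec}
\begin{split}
c_{(0,0)}\sin(\pi bp)\,f(p,r)&=\sum_{p_m\ge1}c_m\sin\bigl(\pi b(h\wedge m-p)\bigr)\,f(h+bm),\\
c_{(0,1)}\sin(\pi bp)\,f(p,r+b)&=-\sum_{p_m\ge1}c_m\sin(\pi b\,h\wedge m)\,f(h+bm).
\end{split}
\end{equation}
Let $\Omega_d$ be the tube $0<\re r<d$, $\re(p/A+r)<d$. Its part with $\re p>0$ is the tube over $d\Delta^\circ$. If $h\in\Omega_{1/b}$, then $h+bm\in\Omega_\kappa$.

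Since $b<1$, the intervals $(0,b^{-1})$ and $(b,\kappa)$ cover $(0,\kappa)$. So eqs.~\eqref{rec} continue $f$ meromorphically to $\Omega_\kappa$, in steps of $b$ in $\re p$. The continuations agree on overlaps, which are convex and meet the previous domain. The only possible poles are on the hyperplanes $p\in b^{-1}\mathbb Z_{\le0}$. By the identity theorem, the dual equations hold on $\Omega_b$.

Suppose that $f$ has a pole, and let $p=p_0$ be the rightmost one. By eqs.~\eqref{rec} it is simple. Its residue is a non-zero holomorphic function on $0<\re r<\kappa$, so the dual of eqs.~\eqref{rec} forces $p_0\in b\mathbb Z$. As $b^2$ is irrational, $p_0=0$.

Let $g(r)$ be the residue of $f$ at $p=0$. The Baxter equations give $g(r+b)=c\,g(r)$ and $g(r+b^{-1})=\tilde c\,g(r)$, with non-zero constants. The first relation extends $g$ to an entire function, and the second then holds everywhere. If $g(\kappa/2)=0$, then $g$ vanishes on $\kappa/2+b\mathbb Z+b^{-1}\mathbb Z$, and hence identically. In that case $f$ has no pole at all. Since $f\mapsto g(\kappa/2)$ is linear, it remains to show that a solution without poles is zero.

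Take $J=[\delta,\kappa-\delta]$, with $\delta>0$ so small that $J$ has length at least $2b$. Let $\mu(\tau)$ be the supremum of $|f|$ over the set
\[
r\in J,\qquad \re p\ge-\tau,\qquad \re p/A+r\le\kappa-\delta/2 .
\]
It is finite for $\tau<0$. For $r\in J$, one of $[r,r+b]$ and $[r-b,r]$ lies in $J$. So for $\re p\le A\delta/2$, one of eqs.~\eqref{rec} expresses $f(p,r)$ through values bounded by $\mu(-\re p-b)$.

Because $r$ is real and $0\le r_m\le1$, the ratios of sines in these formulas are uniformly bounded outside small discs around $b^{-1}\mathbb Z$. Inside the discs we use the maximum principle. We obtain $\mu(\tau)\le\text{const}\cdot\max\{1,\mu(\tau-b/2)\}$.

Thus $f(\cdot,r)$ is holomorphic and of exponential type in the half-plane $\re p\le A\delta/2$, and it decays exponentially on the boundary line. By Carlson's theorem~\cite[\S5.8]{Tit} such a function is zero. This holds for all $r\in J$, so $f=0$.

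\section{Reduction to the Honeycomb}\label{app:honey}

Let $\Gamma$ satisfy (M). Its directed simple cycles are the loops of the cycles $\hat M$, so their classes lie in $\Delta\setminus\{0\}$. By (M), every edge outside $M_0$ lies on such a cycle. So does every edge of $M_0$, being the only incoming edge of its white end. As $\Gamma$ is connected, it is admissible. By move (a) we may assume that all valences are at most three.

\paragraph{A height function.}
Choose a primitive integral linear form which is positive on $\Delta\setminus\{0\}$, and represent it by a real cocycle on $\Gamma$. This cocycle is positive on every directed cycle. By adding a coboundary we can make it positive on every directed edge: subtract a small constant from each edge, and use the shortest path potential.

A corner of a face is a source or a sink exactly when neither of its edges is in $M_0$. The number of such corners is $\sum_v(\deg v-2)$, which is twice the number of faces by Euler's formula. The cocycle sums to zero around a face, so each face has at least one source and one sink. It therefore has exactly one of each, and is bounded by two directed paths of equal length.

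Integrate the cocycle, and in each face join the points of equal height. This gives a fibration of the torus by circles over $\mathbb R/\mathbb Z$, in which the height increases along every edge. After a small perturbation the vertices have distinct heights. So $\Gamma$ is the history of finitely many strands on a circle. A trivalent white vertex splits a strand, and a trivalent black vertex merges two adjacent strands.

\paragraph{The embedding.}
Take $N$ larger than the number of strands on any of the circles. In $\Gamma_{N,L}$ a strand at position $a$ can stay, move to $a-1$, split into $a$ and $a-1$, or merge with a strand at $a-1$. As there is a vacant position, successive single moves bring the strands to any prescribed positions with the same cyclic order. So we can perform the splittings and mergings of $\Gamma$ one after another, and then return the strands to their initial positions. Adding idle steps makes $L$ coprime to $N$. We obtain an admissible subgraph $G_0\subset\Gamma_{N,L}$ which, up to a homeomorphism of the torus, differs from $\Gamma$ only by moves (a).

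\paragraph{The deletions.}
The graph $\Gamma_{N,L}$ is strongly connected. So there is a chain $G_0\subset G_1\subset\dots\subset G_k=\Gamma_{N,L}$ in which each step adds a directed path meeting the previous graph only at its ends. Each $G_j$ contains the edges of $M_0$ at its vertices, so this path starts at a white vertex and ends at a black one. It cuts a disc face into two discs, and hence every $G_j$ is admissible. The path has odd length, so move (a) reduces it to one edge outside $M_0$, which move (b) deletes. This leads from $\Gamma_{N,L}$ to $\Gamma$.

\section{Proof of Eq.~\eqref{LF}}\label{app:L}

Write $\lambda=2\pi b\ell$ and $\chi_n^{(a)}=2\pi b\,p_a$. Then $u=\ii\ell$, and $[p_a,p_c]=\ii/2\pi$ for $a<c$. We first take $0<\re u<\kappa/2N$, so that all factors below are bounded and all integrals converge absolutely.

Since $\Theta_\gamma(2\pi bp)$ is a constant times $\e^{\pi\ii p^2}$, eq.~\eqref{L} says that $\mathcal L_n=\mathcal L^{(N-1)}$, where $\mathcal L^{(0)}=1$ and
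\[
\mathcal L^{(k)}=\frac1{\Phi(p_k+(N-k)\ell)}\ \mathcal L^{(k-1)}\ \Phi(p_k-\ell)\,\e^{2\pi\ii\ell p_k-\pi\ii\ell^2}.
\]
Suppose that $\mathcal L^{(k-1)}$ is written as an integral of $E=\e^{2\pi\ii\sum_{a<k}y_ap_a}$ against a kernel. Put $Y_k=\sum_{a<k}y_a$. For bounded functions $F$ and $G$ we have
\[
F(p_k)\,E\,G(p_k)=E^{1/2}\,F(p_k+\tfrac12Y_k)\,G(p_k-\tfrac12Y_k)\,E^{1/2}.
\]
We expand the middle factor in the exponentials $\e^{2\pi\ii y_kp_k}$, using eq.~\eqref{beta} with $w=y_k-\ell$ and $v=v_k:=Y_k+(N-k+1)\ell$. The kernel of $\mathcal L^{(k)}$ is then that of $\mathcal L^{(k-1)}$ multiplied by
\[
\e^{\pi\ii\ell\,\left((N-k-1)(y_k-\ell)-Y_k-\ell\right)}\ S(\ii\ell-\ii y_k)\ \frac{S(\ii v_{k+1})}{S(\ii v_k)} .
\]
In the product over $k=1,\dots,N-1$ the $y_k$ cancel from the exponent, leaving $\e^{-\pi\ii N(N-1)\ell^2/2}$. The last factor telescopes to $S(\ii\ell+\ii Y_N)/S(\ii N\ell)$.

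With $s_a=u-\ii y_a$ for $a<N$, $s_N=u+\ii Y_N$ and $\dd s=\dd y_1\cdots\dd y_{N-1}$, this is eq.~\eqref{LF}. As a form on $\mathcal G$, its right hand side gives the meromorphic continuation to $\re u>0$.

\end{document}
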